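# The unit equation $x+y=1$ can have almost exponentially many solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Evertse and Beukers–Schlickewei bounded the number of solutions of $x+y=1$ in a multiplicative group of rank $r$ by $e^{O(r)}$. The best previous examples, due to Konyagin and Soundararajan, have about $\exp(r^{0.586})$ solutions. We construct groups of totally real algebraic numbers with at least $\exp(r/(\log r)^5)$ solutions, so the upper bound admits no power saving in the exponent. For four or more variables we obtain $e^{cr}$ nondegenerate solutions, which is optimal up to the constant $c$.

## 1. Introduction

A solution of
$$x_1+\dots+x_k=1 \tag{1}$$
is *nondegenerate* if no nonempty subsum of the left side vanishes. Let $N_k(r)$ be the largest number of nondegenerate solutions in $\Gamma^k$, as $\Gamma$ ranges over the subgroups of $\mathbb C^\times$ of rank at most $r$. The basic example is the group of $S$-units of a number field, where $S$ is a finite set of places containing the infinite ones. This group has rank $|S|-1$.

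### Previous results

Evertse [Ev] proved that $x+y=1$ has at most $3\cdot7^{4|S|}$ solutions in $S$-units, in any number field. Beukers and Schlickewei [BS] proved $N_2(r)\le 2^{16r+8}$. Evertse, Schlickewei and Schmidt [ESS] proved $N_k(r)\le e^{C_kr}$ for $r\ge1$. It was conjectured that the exponential dependence on $r$ can be improved, perhaps to
$$N_k(r)\le \exp(C_k\,r^{1-c_k})\qquad\text{for some }c_k>0; \tag{2}$$
see [ESS] and [BSSZ, §6].

To my knowledge, the best previous lower bounds are the following.

* **Two variables.** Erdős, Stewart and Tijdeman [EST] obtained $\exp((4-\varepsilon)\sqrt{r/\log r})$ solutions. They conjectured that the truth for $S$-units of $\mathbb Q$ is $\exp(r^{2/3+o(1)})$. Konyagin and Soundararajan [KS] obtained $\exp(r^{2-\sqrt2-\varepsilon})$.
* **General $k$.** Granville, and Evertse, Moree, Stewart and Tijdeman, obtained $\exp(c_kr^{1-1/k}(\log r)^{-1/k})$; see [EMST].
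* **Large $k$.** In 2026, Bloom, Sawin, Schildkraut and Zhelezov [BSSZ] obtained exponentially many solutions for all sufficiently large $k$. This disproves (2) for those $k$, but leaves open small $k$, including the classical case $k=2$.

### New results

**Theorem 1.** *Let $\varepsilon>0$. For every sufficiently large $s$ there are a totally real number field $K$ and a set $S$ of at most $s$ places, containing the infinite ones, such that $x+y=1$ has at least*
$$\exp\!\left(\frac{s}{(\log s)^{2+2\sqrt2+\varepsilon}}\right)$$
*solutions in $S$-units of $K$. In particular, for all large $r$,*
$$\exp\!\big(r/(\log r)^5\big)\le N_2(r)\le 2^{16r+8}.$$

**Theorem 2.**

*(a) For every $\varepsilon>0$ and all large $r$, we have $N_3(r)\ge\exp\big(r/(\log r)^{2+\varepsilon}\big)$.*

*(b) There are absolute constants $c>0$ and $r_0$ such that $N_k(r)\ge e^{cr}$ for all $k\ge4$ and $r\ge r_0$.*

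Thus (2) is false for every $k\ge2$, and
$$\lim_{r\to\infty}\frac{\log\log N_k(r)}{\log r}=1 .$$
For $k\ge4$ we get the exact order, $\log N_k(r)\asymp_k r$.

For $k=2,3$ a power of $\log r$ still separates the upper and lower bounds on $\log N_k(r)$. Our fields have growing degree and $S$ contains finite places. So the results do not affect the conjecture of [EST] over $\mathbb Q$, or the corresponding question for ordinary units.

### Method and credit

The starting point is the principle behind the wiretap codes of Luzzi, Vehkalahti and Ling [LVL], which goes back to Lenstra [Le] and Litsyn–Tsfasman [LT]. Let $K$ have degree $n$, discriminant $\Delta$ and root discriminant $\operatorname{rd}(K)=|\Delta|^{1/n}$. The normalized product distance of every ideal lattice of $K$ is bounded below in terms of $\Delta$. As a result, geometry of numbers in $K$ loses only $O(1+\log\operatorname{rd}(K))$ per dimension, uniformly over all ideals. Any larger gain per dimension gives a net gain exponential in $n$. The same principle underlies the recent counterexamples to the unit distance and sum-product conjectures [A+, Sa, BSSZ].

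Our gain comes from products of ideals of small norm. We carry the congruence argument of [KS] over to number fields, with losses uniform in the field. For two variables it then needs about $Q^\sigma(n+\log|\Delta|)$ coprime ideals of norm near $Q$, for any fixed $\sigma>\sqrt2-1$.

The key observation is that $\sqrt2-1<1/2$. A field in which the primes near $\sqrt Q$ are unramified with residue degree at most $2$ supplies about $n\sqrt Q/\log Q$ such ideals. Multiquadratic fields have this property, and their discriminants are small enough to let $Q$ be a power of $\log n$. For four variables the threshold falls to $\sqrt5-2<1/4$. There, towers of constant root discriminant let us keep $Q$ constant.

## 2. Ideal lattices

From now on $K\subset\mathbb R$ is a totally real field of degree $n$ and discriminant $\Delta$. Ideals are nonzero and integral unless stated otherwise, and $\mathrm N$ denotes the absolute norm. Put $\|\alpha\|=\max_\tau|\tau(\alpha)|$, where $\tau$ runs over the embeddings $K\to\mathbb R$. Then $|\mathrm N\alpha|\le\|\alpha\|^n$.

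**Lemma 3.**

*(a) Every ideal $\mathfrak a$ contains some $\alpha>0$ with $\|\alpha\|^n\le\sqrt\Delta\,\mathrm N\mathfrak a$. For this element, $(\alpha)=\mathfrak a\mathfrak c$ with $\mathrm N\mathfrak c\le\sqrt\Delta$.*

*(b) At most $2^n\Delta$ ideals have norm at most $\sqrt\Delta$.*

*(c) For $Y\ge1$, at most $6^n\Delta^{3/2}Y$ ideals have norm at most $Y$.*

*Proof.* (a) The canonical embedding makes $\mathfrak a$ a lattice in $\mathbb R^n$ of covolume $\sqrt\Delta\,\mathrm N\mathfrak a$. Apply Minkowski's theorem to a closed cube, and change the sign of $\alpha$ if necessary. Then $\mathrm N\mathfrak c=|\mathrm N\alpha|/\mathrm N\mathfrak a\le\sqrt\Delta$.

(b) The number of such ideals is at most $\sum_{\mathfrak c}\Delta/(\mathrm N\mathfrak c)^2=\Delta\,\zeta_K(2)\le\Delta\,\zeta(2)^n$.

(c) Distinct $\alpha,\beta\in\mathcal O_K$ have product distance $|\mathrm N(\alpha-\beta)|\ge1$, so $\|\alpha-\beta\|\ge1$. Packing unit cubes shows that, for $B\ge1$, at most $(2B+1)^n\le(3B)^n$ elements of $\mathcal O_K$ satisfy $\|\alpha\|\le B$.

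By (a), each ideal of norm at most $Y$ has the form $(\alpha)\mathfrak c^{-1}$ with $\|\alpha\|^n\le\sqrt\Delta\,Y$ and $\mathrm N\mathfrak c\le\sqrt\Delta$. There are at most $3^n\sqrt\Delta\,Y$ choices for $\alpha$, and at most $2^n\Delta$ for $\mathfrak c$. ∎

## 3. From small primes to many solutions

Call $K$ **$z$-good** if every rational prime $p\in(z,2z]$ is unramified in $K$, and every prime of $K$ above such a $p$ has residue degree at most $2$. Put
$$\sigma_2=\sqrt2-1,\qquad \sigma_3=\tfrac13,\qquad \sigma_4=\sqrt5-2 .$$

**Proposition 4.** *Let $k\in\{2,3,4\}$ and $\sigma_k<\sigma<1/2$. There is $z_0=z_0(k,\sigma)$ with the following property. Let $z\ge z_0$, and let $K$ be a $z$-good totally real field of degree $n$ with*
$$\log\operatorname{rd}(K)\le \frac{z^{1-2\sigma}}{(\log z)^2}. \tag{3}$$
*Then there is a set $S$ of at most $nz$ places of $K$, containing the infinite ones, such that (1) has at least*
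$$\exp\!\left(\frac{n\,z^{1-2\sigma}}{20\log z}\right)$$
*nondegenerate solutions in $S$-units.*

*Proof.* Throughout, "$z$ large" means large in terms of $k$ and $\sigma$ only. Define
$$\delta=\begin{cases}k\sigma+\sigma^2-1,&k=2,4,\\ 3\sigma-1,&k=3.\end{cases}$$
Since $\sigma>\sigma_k$, we have $\delta>0$.

**Step 0: parameters.** Put
$$Q=z^2,\qquad T=\Big\lfloor\frac{nz}{8\log z}\Big\rfloor,\qquad w=\lfloor TQ^{-\sigma}\rfloor,\qquad X=Q^w .$$
For $z$ large there are at least $z/(2\log z)$ primes $p\in(z,2z]$. At least $n/2$ primes $\mathfrak p$ of $K$ lie above each of them. If $\mathfrak p$ has residue degree $f\in\{1,2\}$, then $\mathfrak p^{2/f}$ has norm $p^2$.

We can therefore choose two sets $\mathcal P_1,\mathcal P_2$ of $T$ ideals each, so that these $2T$ ideals are powers of distinct primes and have norms in $[Q,4Q]$.

For $z$ large, the definition of $w$ and hypothesis (3) give
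$$w\ \ge\ \frac{n\,z^{1-2\sigma}}{20\log z}\ \ge\ n+\log\Delta+\log Q. \tag{4}$$
So it suffices to produce $e^w$ solutions.

Write $U\lesssim V$, or $V\gtrsim U$, if $U\le e^{Cw}V$ for an **absolute** constant $C$. By (4), each of $2^n$, $\Delta$ and $Q$ is $\lesssim1$. By Lemma 3(c), for $Y\ge1$,
$$\#\{\mathfrak u:\mathrm N\mathfrak u\le Y\}\lesssim Y. \tag{5}$$

**Step 1: many small elements with known factorization.** Consider the products $\mathfrak a$ of $w$ distinct members of $\mathcal P_1$. Each has norm at most $4^wX$, and their number is
$$\binom Tw\ge(T/w)^w\ge X^\sigma .$$
For each $\mathfrak a$, fix one element $\alpha_{\mathfrak a}$ as in Lemma 3(a). By Lemma 3(b) and (4), the ideal $(\alpha_{\mathfrak a})\mathfrak a^{-1}$ takes at most $2^n\Delta\le e^w$ values. Hence some value $\mathfrak c$ occurs for at least
$$L:=\big\lceil e^{-w}X^\sigma\big\rceil$$
of the products. Keep exactly $L$ of these, and let $A$ be the set of the corresponding elements. Then $|A|=L\gtrsim X^\sigma$, and each $\alpha=\alpha_{\mathfrak a}\in A$ satisfies
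$$\alpha>0,\qquad(\alpha)=\mathfrak a\mathfrak c,\qquad\|\alpha\|^n\le\sqrt\Delta\,4^wX. \tag{6}$$
For $z$ large we also have $16\le L\le X$.

**Step 2: many sums with a common cofactor.** Let $(\epsilon_1,\dots,\epsilon_k)$ be $(1,-1)$, $(1,1,1)$ or $(1,1,-1,-1)$, for $k=2,3,4$ respectively. For $\boldsymbol\alpha\in A^k$ put
$$D(\boldsymbol\alpha)=\epsilon_1\alpha_1+\dots+\epsilon_k\alpha_k .$$
Call $\boldsymbol\alpha$ *admissible* if no nonempty subsum of this expression vanishes. In particular, an admissible tuple has $D(\boldsymbol\alpha)\neq0$. By (6),
$$|\mathrm N D(\boldsymbol\alpha)|\le k^n\sqrt\Delta\,4^wX\lesssim X. \tag{7}$$

**Claim.** *There are an ideal $\mathfrak u$ with $\mathrm N\mathfrak u\lesssim X$ and a set $\mathcal G$ of admissible tuples with $|\mathcal G|\gtrsim X^\delta$, such that every $\boldsymbol\alpha\in\mathcal G$ satisfies*
$$(D(\boldsymbol\alpha))=\mathfrak m\,\mathfrak u \tag{8}$$
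*for some product $\mathfrak m$ of members of $\mathcal P_2$. The product may be empty and may depend on $\boldsymbol\alpha$.*

Suppose first that $k=3$. All $L^3$ tuples are admissible, since the elements of $A$ are positive. By (5) and (7), the ideal $(D(\boldsymbol\alpha))$ takes $\lesssim X$ values. So some value $\mathfrak u$ is taken $\gtrsim X^{3\sigma-1}$ times. This proves the claim with $\mathfrak m=(1)$.

Now let $k\in\{2,4\}$. Let $m\ge0$ be the largest integer with $(4Q)^m\le L/16$. Then $m\le w$, because $L\le X$. By maximality,
$$Q^m>\frac{L}{16\cdot4^{m+1}Q}\gtrsim X^\sigma .$$
Let $\mathcal M$ be the set of products of $m$ distinct members of $\mathcal P_2$. Since $m\le w\le TQ^{-\sigma}$,
$$|\mathcal M|=\binom Tm\ge Q^{\sigma m}\gtrsim X^{\sigma^2}.$$
Every $\mathfrak m\in\mathcal M$ satisfies $Q^m\le\mathrm N\mathfrak m\le L/16$.

Fix $\mathfrak m\in\mathcal M$, and sort the tuples in $A^{k/2}$ by their sum modulo $\mathfrak m$. By the Cauchy–Schwarz inequality,
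$$\#\{\boldsymbol\alpha\in A^k:D(\boldsymbol\alpha)\in\mathfrak m\}\ \ge\ \frac{L^k}{\mathrm N\mathfrak m}\ \ge\ 16L^{k-1}.$$
There are at most $15$ nonempty subsums. Each vanishes for at most $L^{k-1}$ tuples, since its vanishing determines one coordinate from the others. So at least $L^{k-1}$ admissible tuples have $D(\boldsymbol\alpha)\in\mathfrak m$.

Summing over $\mathfrak m$ gives $\gtrsim X^{(k-1)\sigma+\sigma^2}$ pairs $(\mathfrak m,\boldsymbol\alpha)$ with $\boldsymbol\alpha$ admissible and $D(\boldsymbol\alpha)\in\mathfrak m$. For each pair, $(D(\boldsymbol\alpha))\mathfrak m^{-1}$ is an integral ideal. By (7), its norm is $\lesssim X/Q^m\lesssim X^{1-\sigma}$. By (5), a single ideal $\mathfrak u$ therefore arises from
$$\gtrsim X^{(k-1)\sigma+\sigma^2-(1-\sigma)}=X^\delta$$
pairs. These pairs have distinct tuples, because $\boldsymbol\alpha$ and $\mathfrak u$ determine $\mathfrak m$. This proves the claim.

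**Step 3: the set $S$.** Let $S$ consist of the $n$ infinite places, the $2T$ primes dividing members of $\mathcal P_1\cup\mathcal P_2$, and the primes dividing $\mathfrak c\mathfrak u$.

Since $\mathrm N(\mathfrak c\mathfrak u)\lesssim X$, there are at most $\log_2\mathrm N(\mathfrak c\mathfrak u)=O(w\log Q)$ primes of the last kind. Using $n\le w\le TQ^{-\sigma}$, we get for $z$ large
$$|S|\le2T+O(TQ^{-\sigma}\log Q)\le3T\le nz .$$

For $\boldsymbol\alpha\in\mathcal G$ put
$$x_i=\frac{\epsilon_i\alpha_i}{D(\boldsymbol\alpha)}\qquad(1\le i\le k). \tag{9}$$
By (6) and (8), these are $S$-units. They sum to $1$, and the solution is nondegenerate because $\boldsymbol\alpha$ is admissible.

**Step 4: few tuples give the same solution.** Let $\boldsymbol\alpha\in\mathcal G$. Write $(\alpha_i)=\mathfrak a_i\mathfrak c$, and let $\mathfrak g=\gcd(\mathfrak a_1,\dots,\mathfrak a_k)$. This is a product of distinct members of $\mathcal P_1$. It divides $(D(\boldsymbol\alpha))=\mathfrak m\mathfrak u$ and is coprime to $\mathfrak m$, so it divides $\mathfrak u$.

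At most $\log\mathrm N\mathfrak u/\log Q=O(w)$ members of $\mathcal P_1$ divide $\mathfrak u$. Hence $\mathfrak g$ takes at most $2^{O(w)}\lesssim1$ values on $\mathcal G$.

Let $\mathfrak x$ be the fractional ideal generated by $x_1,\dots,x_k$. Then $\mathfrak x=\mathfrak c\mathfrak g\,(D(\boldsymbol\alpha))^{-1}$, and so
$$\mathfrak a_i=(x_i)\,\mathfrak x^{-1}\mathfrak g .$$
Thus the solution and $\mathfrak g$ together determine every $\mathfrak a_i$. They therefore determine every $\alpha_i=\alpha_{\mathfrak a_i}$. So each fibre of the map (9) has size $\lesssim1$.

The number of distinct solutions is therefore at least
$$e^{-Cw}X^\delta=(e^{-C}Q^\delta)^w$$
for an absolute constant $C$. For $z$ large this is at least $e^w$. ∎

## 4. The fields

Let $q_1<q_2<\cdots$ be the primes congruent to $1$ modulo $4$. The prime number theorem for arithmetic progressions gives $q_t=O(t\log t)$ for $t\ge2$. Hence $\log(q_1\cdots q_t)=O(t\log t)$.

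### Proof of Theorems 1 and 2(a)

Let
$$K_t=\mathbb Q(\sqrt{q_1},\dots,\sqrt{q_t}).$$
This is the compositum of real quadratic fields with pairwise coprime discriminants $q_i$. So it is totally real, has degree $2^t$, and has root discriminant $(q_1\cdots q_t)^{1/2}$.

Its Galois group is $(\mathbb Z/2)^t$, so every Frobenius element has order at most $2$. Therefore $K_t$ is $z$-good whenever $z\ge q_t$.

Let $k\in\{2,3\}$. Fix $\sigma\in(\sigma_k,1/2)$ and $a>1/(1-2\sigma)$. For large $s$ put
$$z=(\log s)^a,\qquad t=\lfloor\log_2(s/z)\rfloor,\qquad n=2^t ,$$
so that $s/(2z)<n\le s/z$.

Both $q_t$ and $\log\operatorname{rd}(K_t)$ are $O(\log s\,\log\log s)$. Since $a(1-2\sigma)>1$, for large $s$ the field $K_t$ is $z$-good and satisfies (3).

Proposition 4 now gives a set $S$ with $|S|\le nz\le s$. The logarithm of the number of nondegenerate $S$-unit solutions of (1) is at least
$$\frac{n\,z^{1-2\sigma}}{20\log z}\ \ge\ \frac{s}{40\,z^{2\sigma}\log z}\ =\ \frac{s}{(\log s)^{2\sigma a+o(1)}} .$$
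By taking $\sigma$ close to $\sigma_k$ and $a$ close to $1/(1-2\sigma)$, we can make $2\sigma a$ arbitrarily close to
$$\frac{2\sigma_k}{1-2\sigma_k}=\begin{cases}2+2\sqrt2=4.828\ldots,&k=2,\\ 2,&k=3.\end{cases}$$
The $S$-unit group has rank less than $s$, so both results follow. ∎

### Proof of Theorem 2(b)

We use the following consequence of the Golod–Shafarevich theorem. It is contained in Sawin [Sa, Lemma 11(4)], and rests on the method of Hajir, Maire and Ramakrishna [HMR].

**Tower theorem.** *Let $R$ be a set of $t$ odd primes, an odd number of which are congruent to $3$ modulo $4$. Let $F=\mathbb Q\big(\sqrt{\prod_{q\in R}q}\big)$. Let $P$ be a finite set of primes with*
$$t+2|P|+1\le(t-1)^2/4 . \tag{10}$$
*Then $F$ has an infinite, totally real, everywhere unramified Galois pro-$2$ extension with the following property. Each prime of $F$ above a prime $p\in P$ has residue degree at most $2$ in this extension, and residue degree $1$ if $p$ is inert in $F$.*

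For large $z$, take
$$t=\lceil4\sqrt z\,\rceil,\qquad R=\{3,q_1,\dots,q_{t-1}\},\qquad P=\{p\text{ prime}:z<p\le2z\}.$$
Since $|P|\le z$, inequality (10) holds. All primes in $R$ are smaller than $z$, so the primes in $P$ are unramified in $F$.

An infinite pro-$2$ group has an open subgroup of index $2^j$ for every $j\ge0$. Taking fixed fields gives a totally real field $K$ of each degree $n=2,4,8,\dots$. Each such $K$ is $z$-good, because residue degrees multiply in towers. Since $K/F$ is unramified,
$$\log\operatorname{rd}(K)=\log\operatorname{rd}(F)=\tfrac12\log\Big(4\prod_{q\in R}q\Big)=O(\sqrt z\,\log z).$$

Take $\sigma=0.24$, which exceeds $\sigma_4=0.236\ldots$. Then $1-2\sigma=0.52>1/2$. So we can fix one absolute constant $z\ge z_0(4,\sigma)$ for which (3) holds for all these fields.

Given $s\ge2z$, choose such a field with $s/(2z)<n\le s/z$. Proposition 4 gives a group $\Gamma\subset K^\times$ of rank less than $s$ in which $x_1+x_2+x_3+x_4=1$ has at least $e^{c's}$ nondegenerate solutions, where
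$$c'=\frac{1}{40\,z^{0.48}\log z}.$$
This proves the case $k=4$.

For $k>4$, let $\theta$ be a transcendental real number. Adjoin $\theta$ and $1-(k-4)\theta$ to $\Gamma$, which raises the rank by at most $2$. In each solution, replace $x_4$ by the $k-3$ terms
$$\underbrace{\theta x_4,\ \dots,\ \theta x_4}_{k-4},\qquad\big(1-(k-4)\theta\big)x_4 .$$
A subsum containing some but not all of these terms is a polynomial of degree one in $\theta$ with algebraic coefficients, so it is nonzero. Every other nonempty subsum equals a nonempty subsum of the original solution. Hence the new solutions are nondegenerate, and distinct original solutions give distinct new ones.

Thus $N_k(s+2)\ge e^{c's}$ for all $k\ge4$ and $s\ge2z$. Theorem 2(b) follows with $c=c'/2$. ∎
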